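\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rmk}[thrm]{Remark}
\newtheorem{ques}[thrm]{Question}

\newcommand{\mult}{\mathrm{mult}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{Small Seshadri Constants on Dense Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Seshadri constant measures the positivity of an ample line bundle near a point.  By \cite{ekl95}, at a very general point of a complex projective variety it has a positive lower bound independent of the line bundle.  We show that there need not be such a bound on any open set: we construct a smooth threefold with a dense set of points at each of which the Seshadri constants of ample line bundles are arbitrarily small.  We also give examples with ample canonical bundle in every dimension at least three.
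\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$ and let $L$ be an ample line bundle on $X$.  The positivity of $L$ near a point $x$ is measured by the Seshadri constant
\begin{equation*}
\varepsilon(L,x) := \inf_{C \ni x} \frac{L \cdot C}{\mult_{x} C}
\end{equation*}
where $C$ varies over the irreducible curves through $x$.  This number was introduced in \cite{demailly92}.  It governs the jets at $x$ that are generated by the multiples of $L$ and by their adjoint bundles.  In applications one wants lower bounds that do not involve $L$, so it is natural to consider
\begin{equation*}
\varepsilon(X,x) := \inf \{ \, \varepsilon(L,x) \, | \, L \textrm{ is an ample line bundle on } X \, \}.
\end{equation*}

This quantity is well understood when $x$ avoids a countable union of proper subvarieties.  For such points \cite{el93} proves that $\varepsilon(X,x) \geq 1$ when $n=2$, and \cite{ekl95} proves that $\varepsilon(X,x) \geq 1/n$ in general.  (These papers fix $L$, but there are only countably many numerical classes to consider.)  At special points there is no bound in terms of $n$, by examples of Miranda described in \cite{lazarsfeld04} Section 5.2.  Recently \cite{hp26} produced such examples on a blow-up of any given surface.  In these constructions the variety changes as the Seshadri constant decreases, and \cite{demailly92} Question 6.9 asks whether $\varepsilon(X,x)$ is bounded away from zero when $X$ is fixed.

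In view of \cite{ekl95}, one might hope that this is true at least after deleting a proper closed subset of $X$.  In other words, one might hope to replace ``very general'' by ``general'' at the cost of a constant depending on $X$.  We show that even this generic form of Demailly's question has a negative answer.

\begin{thrm} \label{maintheorem}
There is a smooth projective threefold $X$ over $\mathbb{C}$ and a morphism $\pi: X \to \PP^{1}$ whose general fiber is an abelian surface, with $K_{X} = \pi^{*}\OO(2)$, satisfying the following conditions.
\begin{enumerate}
\item Let $\Gamma \subset X$ be any section of $\pi$ and let $m$ be a positive integer.  There is an ample line bundle $L$ on $X$ such that every point $x \in \Gamma$ lies on an irreducible curve $C$ with
\begin{equation*}
L \cdot C = 1 \qquad \textrm{and} \qquad \mult_{x} C \geq m.
\end{equation*}
\item The union of the sections of $\pi$ is dense in $X$ in the Euclidean topology.
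\end{enumerate}
In particular $\varepsilon(X,x) = 0$ for every $x$ in a dense subset of $X$.
\end{thrm}

Thus the local positivity of ample line bundles on $X$ is not uniform on any non-empty open set $U$, even a Euclidean one:
\begin{itemize}
\item The function $x \mapsto \varepsilon(X,x)$ takes both the value $0$ and values at least $1/3$ on $U$.
\item For every $m$ there is an ample $L$ such that none of the linear series $|L|, |2L|, \ldots, |mL|$ defines a finite-to-one morphism on $U$.
\end{itemize}
These statements are proved in Section \ref{threefoldsection}.

\subsection{Idea of the Construction}

Miranda starts from a surface fibered in irreducible curves, one of which is very singular.  Adding many fibers to a section gives an ample divisor of degree $1$ on the singular curve.  To use this idea on a fixed variety we need infinitely many fibrations in curves.  The fibers must become arbitrarily singular, and each fibration must carry a relatively ample line bundle of small degree.

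Our threefold is the fiber product of two elliptic K3 surfaces $f: S \to \PP^{1}$ and $f': S' \to \PP^{1}$, in the manner of \cite{schoen88}.  If $q$ and $q'$ are further elliptic fibrations on $S$ and $S'$, then $(q,q')$ fibers $X$ in curves of the form $Q \times_{\PP^{1}} Q'$.  Such a curve has a point of multiplicity at least $m$ when $Q$ and $Q'$ both have contact of order $m$ with the fibers of $f$ and $f'$ over the same point of $\PP^{1}$.

To produce this contact we take $q = f \circ g^{-1}$, where $g$ is an automorphism that agrees with the identity to high order along an entire section of $f$.  We obtain $g$ as an iterated commutator in a group preserving two rational curves that meet once.  Groups of automorphisms that preserve a rational curve, or fix it pointwise, have been used in \cite{lesieutre18}, \cite{do19}, and \cite{oy19}.  The fact that commutators improve the contact with the identity is classical; see for example \cite{ghys93}.  Since translations permute the sections transitively, what happens along one section of $\pi$ happens along all of them.

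The remaining issue is arithmetic.  We find a line bundle of degree $1$ on $Q \times_{\PP^{1}} Q'$ when the degrees of $Q$ and $Q'$ over $\PP^{1}$ are coprime.  However, a long commutator may act trivially on the N\'eron-Severi group modulo a large power of a prime, and this power then divides the degree of $Q$.  We choose the surfaces so that the degree can be controlled at every prime but one.  The exceptional prime is $7$ for $S$ and $19$ for $S'$.

\subsection{Other Varieties}

The conclusion passes to products and to finite covers, and so it also occurs for varieties of general type.

\begin{thrm} \label{generaltypetheorem}
For every $n \geq 3$ there is a smooth complex projective variety $Y$ of dimension $n$ with $K_{Y}$ ample such that $\varepsilon(Y,y) = 0$ for every $y$ in a Euclidean dense subset of $Y$.
\end{thrm}

We do not settle either form of Demailly's question for surfaces.  As we recall in Proposition \ref{obstructions}, a single point with $\varepsilon(X,x) = 0$ on a surface would contradict the Bounded Negativity Conjecture.

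\subsection{Organization}  Section \ref{preliminaries} collects the background we need.  Section \ref{groupsection} proves a congruence property of a reflection group, and Section \ref{k3section} lets a subgroup of this group act on a K3 surface to produce tangent elliptic fibrations.  Section \ref{fiberproductsection} constructs ample line bundles on fiber products.  Theorems \ref{maintheorem} and \ref{generaltypetheorem} are proved in Section \ref{threefoldsection}.

\section{Preliminaries} \label{preliminaries}

We work over $\mathbb{C}$, and all varieties are projective.  A fibration is a surjective morphism with connected fibers.  For a group $G$ we write $G^{(0)} = G$ and $G^{(j+1)} = [G^{(j)},G^{(j)}]$.  The dual of a lattice $N$ is denoted by $N^{*}$, and a root of $N$ is an element of square $-2$.

\subsection{Seshadri Constants}

Degree and multiplicity are both additive.  Thus $\varepsilon(L,x) \leq (L \cdot C)/\mult_{x}C$ for every effective $1$-cycle $C$ through $x$, whether or not it is irreducible.  The next lemma relates singular curves to linear series.

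\begin{lem} \label{linearseries}
Let $B$ be a line bundle on a smooth variety $X$ and let $C$ be an irreducible curve through $x$.  If $|B|$ defines a finite-to-one morphism on a Euclidean neighborhood of $x$, then $B \cdot C \geq \mult_{x}C$.
\end{lem}

\begin{proof}
The morphism is not constant on $C$ near $x$.  Hence some divisor in $|B|$ contains $x$ but not $C$.  Its local intersection number with $C$ at $x$ is at least $\mult_{x}C$.
\end{proof}

\subsection{K3 Surfaces}

Let $N$ be an even lattice of signature $(1,\rho-1)$.  The hyperplanes orthogonal to the roots of $N$ form a locally finite family in the open set $\{ v \in N_{\RR} \, | \, v^{2} > 0 \}$.  The connected components of their complement in this set are called chambers, and the isometry group of $N$ permutes the chambers transitively.  We will use the following standard results.

\begin{thrm}[\cite{morrison84}, Corollary 2.9] \label{existenceofk3}
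Every even lattice of signature $(1,\rho-1)$ with $\rho \leq 10$ is the N\'eron-Severi lattice of a projective K3 surface.
\end{thrm}

\begin{thrm}[\cite{huybrechts16}, Chapters 2, 7, 8, 11, and 14] \label{k3facts}
Let $S$ be a projective K3 surface and set $N = \NS(S)$.
\begin{enumerate}
\item The ample cone is a chamber.  A root is effective iff it is positive on an ample class.  Every irreducible curve of negative square is a smooth rational curve whose class is a root.
\item Suppose that an isometry of $N$ preserves the ample cone and acts trivially on $N^{*}/N$.  Then it is induced by a unique automorphism of $S$ that acts trivially on the transcendental lattice.  In particular this automorphism preserves the holomorphic $2$-form.
\item A primitive nef class of square $0$ is the class of a fiber of a genus one fibration $S \to \PP^{1}$.  This fibration has no multiple fibers, and the classes of the components of a reducible fiber are roots.
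\item Suppose that such a fibration has a section and that all its fibers are irreducible.  Then the sections form a finitely generated abelian group of rank $\mathrm{rk}(N) - 2$, which acts on $S$ by fiberwise translation.
\end{enumerate}
\end{thrm}

\subsection{Jets of Automorphisms}

The following lemma is our source of high order contact.

\begin{lem} \label{commutators}
Let $S$ be a K3 surface and let $G$ be a group acting on $S$ and preserving the holomorphic $2$-form.  Suppose that $G$ preserves a smooth rational curve $R$ and fixes a point of $R$.  Then for every $m \geq 2$ and every $x \in R$, the group $G^{(m+1)}$ fixes $x$ and acts trivially on $\OO_{S,x}/\mm_{x}^{m}$.
\end{lem}

\begin{proof}
The group $G$ acts on $R \cong \PP^{1}$ through the group of affine transformations of a line, whose second derived subgroup is trivial.  Thus $G^{(2)}$ fixes every point $x \in R$.  The derivative at $x$ of an element of $G^{(2)}$ is the identity on $T_{x}R$ and has determinant $1$.  Linear maps of this kind commute with each other, so $G^{(3)}$ acts trivially on $T_{x}S$.  This is the case $m=2$.

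For $m \geq 2$ the kernel of
\begin{equation*}
\Aut(\OO_{S,x}/\mm_{x}^{m+1}) \to \Aut(\OO_{S,x}/\mm_{x}^{m})
\end{equation*}
is the additive group $\mathrm{Hom}(\mm_{x}/\mm_{x}^{2},\mm_{x}^{m}/\mm_{x}^{m+1})$.  Since this group is abelian, the statement for $m$ implies the statement for $m+1$.
\end{proof}

\section{A Hyperbolic Reflection Group} \label{groupsection}

In this section we find elements that lie deep in the derived series of a congruence subgroup and have a prescribed reduction away from the level.  This is an instance of strong approximation, but for our lattice it can be checked by hand.

Let $\Lambda$ be the lattice with basis $\alpha_{1},\ldots,\alpha_{6}$ and the following bilinear form.  We set $\langle \alpha_{i},\alpha_{i} \rangle = -2$.  We set $\langle \alpha_{i},\alpha_{j} \rangle = 1$ and call $i$ and $j$ adjacent when $\{i,j\}$ is one of
\begin{equation*}
\{1,2\}, \; \{2,3\}, \; \{3,4\}, \; \{4,5\}, \; \{5,1\}, \; \{5,6\}.
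\end{equation*}
All other products are $0$.  Define
\begin{equation*}
\theta = \alpha_{1} + \alpha_{2} + \alpha_{3} + \alpha_{4}, \qquad e = \theta + \alpha_{5}, \qquad \lambda = 2e + \alpha_{6}.
\end{equation*}
Then $e$ is orthogonal to $\alpha_{1},\ldots,\alpha_{5}$ and $\langle e,\alpha_{6} \rangle = 1$.  So $\Lambda$ is the orthogonal sum of the negative definite lattice of type $A_{4}$ spanned by $\alpha_{1},\ldots,\alpha_{4}$ and the hyperbolic plane spanned by $e$ and $\alpha_{6}$.  In particular $\Lambda$ is even of signature $(1,5)$.  We also have
\begin{equation*}
\langle \lambda,\lambda \rangle = 2, \qquad \langle \lambda,\alpha_{5} \rangle = 1, \qquad \langle \lambda,\alpha_{i} \rangle = 0 \textrm{ for } i \neq 5.
\end{equation*}

For a root $\alpha$ let $s_{\alpha}(v) = v + \langle v,\alpha \rangle \alpha$, and write $s_{i} = s_{\alpha_{i}}$.  For $i \neq j$ the product $s_{i}s_{j}$ has order $3$ if $i$ and $j$ are adjacent and order $2$ otherwise.

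\begin{defn}
Let $W$ be the group generated by $s_{1},\ldots,s_{6}$.  For a positive integer $k$, we define the normal subgroup $W(k)$ to be the kernel of the action of $W$ on $\Lambda^{*}/k\Lambda$.
\end{defn}

Let $\mathcal{C}$ denote the component of $\{ v \in \Lambda_{\RR} \, | \, \langle v,v \rangle > 0 \}$ that contains $\lambda$.  Each $s_{i}$ is the reflection in a vector of negative square, so $W$ preserves $\mathcal{C}$.

\begin{lem} \label{approximation}
Let $p$ and $M$ be coprime positive integers.  Then every product of an even number of the $s_{i}$ lies in $W(p)W(M)$.
\end{lem}

\begin{proof}
Since $\theta$ is a root of the $A_{4}$ summand, $s_{\theta}$ lies in the group generated by $s_{1},\ldots,s_{4}$.  Set $t = s_{5}s_{\theta}$.  Using $\alpha_{5} = e - \theta$ and induction on $k$, we find
\begin{equation*}
t^{k}(v) = v - k \langle v,e \rangle \theta + \left( k \langle v,\theta \rangle + k^{2} \langle v,e \rangle \right) e.
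\end{equation*}
Thus $t^{k} \in W(k)$ for every $k$.  Since $p$ and $M$ are coprime, $t \in W(p)W(M)$.

We now work in the quotient $W/W(p)W(M)$, where $s_{5} = s_{\theta}$.  If two adjacent generators commute in this quotient then they are equal, because their product has order dividing both $2$ and $3$.  The element $s_{6}$ commutes with $s_{1},\ldots,s_{4}$, hence with $s_{\theta} = s_{5}$.  So $s_{5} = s_{6}$.  Then $s_{1}$ commutes with $s_{5}$, so that $s_{1} = s_{6}$.  Repeating this step for $s_{2}$, $s_{3}$, and $s_{4}$ shows that all six generators have the same image, and the lemma follows.
\end{proof}

\begin{prop} \label{deepelement}
Let $p$ and $M$ be coprime positive integers.  For every $j \geq 0$ there is an element $g \in W(p)^{(j)}$ such that
\begin{equation*}
g(\lambda) \equiv \lambda + \alpha_{5} \pmod{M\Lambda}.
\end{equation*}
\end{prop}

\begin{proof}
The roots $\alpha_{5},\alpha_{1},\alpha_{2},\alpha_{3}$ form a diagram of type $A_{4}$, so the corresponding reflections generate a symmetric group on five letters.  Let $H$ be its alternating subgroup.  By Lemma \ref{approximation}, the image of $W(p)$ in $W/W(M)$ contains the image of $H$.  Since $H$ is perfect, the image of $W(p)^{(j)}$ also contains the image of $H$.  Choose $g \in W(p)^{(j)}$ with the same image as $s_{5}s_{1} \in H$.  Then $g(\lambda)$ is congruent modulo $M\Lambda$ to $s_{5}s_{1}(\lambda) = \lambda + \alpha_{5}$.
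\end{proof}

\section{Tangent Elliptic Fibrations} \label{k3section}

The goal of this section is the following theorem.

\begin{thrm} \label{tangentfibrations}
Let $p$ be $7$ or $19$.  There is a K3 surface $S$, an elliptic fibration $f: S \to \PP^{1}$ with integral fibers, and a section $R$ of $f$ with the following property.  For any $m \geq 2$ and any positive integer $M$ prime to $p$, there is a fibration $q: S \to \PP^{1}$ such that:
\begin{enumerate}
\item Every fiber of $q$ is integral and $R$ is a section of $q$.
\item The intersection number of a fiber of $q$ with a fiber of $f$ is congruent to $p$ modulo $M$.
\item Let $x \in R$, let $Q$ be the fiber of $q$ through $x$, and let $u$ be a local coordinate on $\PP^{1}$ centered at $f(x)$.  Then $Q$ is smooth at $x$ and $(u \circ f)|_{Q}$ vanishes to order at least $m$ at $x$.
\end{enumerate}
Furthermore $f$ has a section of infinite order.
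\end{thrm}

\subsection{The Surfaces}

Fix $p \in \{7,19\}$.  Let $A$ be the negative definite lattice with basis $r_{1},r_{2}$ satisfying $r_{1}^{2} = r_{2}^{2} = -2$ and $r_{1} \cdot r_{2} = 1$.  Its roots are $\pm r_{1}$, $\pm r_{2}$, and $\pm(r_{1}+r_{2})$.  Let $N$ be the group $A \oplus \Lambda$ with the form
\begin{equation*}
(b + \mu) \cdot (b' + \mu') = b \cdot b' + p \langle \mu,\mu' \rangle \qquad (b,b' \in A, \; \mu,\mu' \in \Lambda).
\end{equation*}
This is an even lattice of signature $(1,7)$.  We let $W$ act on $N$, trivially on the summand $A$.  If $b + \mu$ is a root of $N$, then
\begin{equation} \label{rootequation}
-b^{2} = 2 + p \langle \mu,\mu \rangle.
\end{equation}
The left side is non-negative and $p > 2$, so $\langle \mu,\mu \rangle \geq 0$.  Thus $\mu$ lies in $\overline{\mathcal{C}}$ or in $-\overline{\mathcal{C}}$, and $\langle \lambda,\mu \rangle \neq 0$ unless $\mu = 0$.

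\begin{prop} \label{thesurface}
There is a K3 surface $S$ and an identification $\NS(S) = N$ such that:
\begin{enumerate}
\item The class $\lambda$ is nef.  The effective roots are $r_{1}$, $r_{2}$, $r_{1} + r_{2}$, and the roots $b + \mu$ with $\mu \in \overline{\mathcal{C}} \setminus \{0\}$.
\item $r_{1}$ and $r_{2}$ are the classes of smooth rational curves $R_{1}$ and $R_{2}$ meeting in one point.
\item The action of $W(p)$ on $N$ is induced by an action on $S$ that preserves $R_{1}$, $R_{2}$, and the holomorphic $2$-form.
\end{enumerate}
\end{prop}

\begin{proof}
Theorem \ref{existenceofk3} gives a surface $S$ with $\NS(S) \cong N$.  The only roots orthogonal to $\lambda$ are those of $A$.  By local finiteness of the root hyperplanes, for all small $\eta > 0$ the class $\lambda - \eta(r_{1}+r_{2})$ has the same sign as $\lambda$ on every other root.  It is also positive on $r_{1}$ and $r_{2}$.  So these classes lie in a single chamber, and we choose the identification so that this chamber is the ample cone.  This proves (1).

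Since $\lambda$ is big and nef and $\lambda \cdot r_{1} = 0$, every component of an effective divisor of class $r_{1}$ is orthogonal to $\lambda$.  By the Hodge index theorem it has negative square, so its class is $r_{1}$, $r_{2}$, or $r_{1}+r_{2}$.  Hence the divisor is a single smooth rational curve $R_{1}$.  The same argument applies to $r_{2}$, and $R_{1} \cdot R_{2} = 1$.  This proves (2).

The group $W$ preserves $\mathcal{C}$.  Thus it preserves the positive cone of $S$ and, by (1), the set of effective roots.  So it preserves the ample cone.  We have
\begin{equation*}
N^{*}/N = A^{*}/A \oplus \left( \tfrac{1}{p}\Lambda^{*} \right)/\Lambda \cong A^{*}/A \oplus \Lambda^{*}/p\Lambda
\end{equation*}
and $W(p)$ acts trivially on this group.  Theorem \ref{k3facts} (2) now gives the action on $S$; it is a group action by uniqueness.  Each $R_{i}$ is preserved since it is the only curve in its class.
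\end{proof}

\subsection{The Fibrations}

Define
\begin{equation*}
a = \begin{cases} -2r_{1} - 3r_{2} & \textrm{if } p = 7, \\ -3r_{1} - 5r_{2} & \textrm{if } p = 19. \end{cases}
\end{equation*}
In both cases $a^{2} = -2p$, $a \cdot r_{1} = 1$, and $a \cdot r_{2} > 0$.  Set $F = a + \lambda$.  Then $F^{2} = 0$ and $F \cdot r_{1} = 1$, so that $F$ is primitive.

\begin{lem} \label{thefibration}
$F$ is the class of a fiber of an elliptic fibration $f: S \to \PP^{1}$.  Every fiber of $f$ is integral and $R_{1}$ is a section.
\end{lem}

\begin{proof}
We first show that $F$ is nef.  Since $F \cdot \lambda = 2p > 0$, the class $F$ lies in the closure of the positive cone, so it suffices to test it on the effective roots.  It is positive on $r_{1}$ and $r_{2}$.  Let $b + \mu$ be an effective root with $\mu \neq 0$ and set $k = \langle \lambda,\mu \rangle \geq 1$.  Then
\begin{equation*}
F \cdot (b + \mu) = a \cdot b + pk.
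\end{equation*}
The Cauchy-Schwarz inequality in $A$ and equation (\ref{rootequation}) give
\begin{equation*}
(a \cdot b)^{2} \leq 4p + 2p^{2} \langle \mu,\mu \rangle.
\end{equation*}
Since $\Lambda$ has signature $(1,5)$ we also have $2\langle \mu,\mu \rangle \leq k^{2}$.  If $k=1$, then $\langle \mu,\mu \rangle = 0$ and $(a \cdot b)^{2} \leq 4p < p^{2}$.  If $k \geq 2$, then
\begin{equation*}
(a \cdot b)^{2} \leq 4p + p^{2}k^{2} < (pk+1)^{2}.
\end{equation*}
In either case the integer $a \cdot b$ has absolute value at most $pk$.  Thus $F$ is nef, and Theorem \ref{k3facts} (3) gives the fibration $f$.  The curve $R_{1}$ is a section because $F \cdot r_{1} = 1$.

To see that the fibers are integral, we must check that no root $b + \mu$ is orthogonal to $F$.  Such a root would satisfy $a \cdot b \equiv 0 \pmod{p}$.  The lattice $A$ has discriminant $3$, so $A/pA$ is a non-degenerate plane.  The image of $a$ is a non-zero isotropic vector in this plane and therefore spans its own orthogonal complement.  So $b$ is a multiple of $a$ modulo $p$, and $b^{2} \equiv 0 \pmod{p}$.  This contradicts equation (\ref{rootequation}).
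\end{proof}

\begin{proof}[Proof of Theorem \ref{tangentfibrations}:]
Take $S$ and $f$ as above and set $R = R_{1}$.  By Theorem \ref{k3facts} (4) the group of sections of $f$ has rank $6$, so it has an element of infinite order.

Given $m$ and $M$, choose $g \in W(p)^{(m+1)}$ as in Proposition \ref{deepelement}.  We regard $g$ as an automorphism of $S$ and set $q = f \circ g^{-1}$.  The fibers of $q$ are the images under $g$ of the fibers of $f$, and $g(R) = R$.  This proves (1).

The fibers of $q$ have class $g(F) = a + g(\lambda)$, which is congruent to $F + \alpha_{5}$ modulo $MN$.  Thus
\begin{equation*}
F \cdot g(F) \equiv F \cdot \alpha_{5} = p\langle \lambda,\alpha_{5} \rangle = p \pmod{M}
\end{equation*}
proving (2).

The group $W(p)$ preserves $R$ and fixes the point $R_{1} \cap R_{2}$.  By Lemma \ref{commutators}, for every $x \in R$ we have $q(x) = f(x)$ and
\begin{equation*}
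u \circ f \equiv u \circ q \pmod{\mm_{x}^{m}}.
\end{equation*}
The function $u \circ q$ vanishes on $Q$, and $Q$ is smooth at $x$ since $Q \cdot R = 1$.  This proves (3).
\end{proof}

\begin{rmk}
For every $g \in W(p)$ the number $F \cdot g(F)$ is divisible by $p$.  This is why we will use two different surfaces to obtain coprime degrees.
\end{rmk}

\subsection{Density of Sections}

We will also need the following well-known fact; compare \cite{cantat01}.  We include the short proof.

\begin{lem} \label{density}
Let $f: S \to \PP^{1}$ be an elliptic K3 surface with a zero section and let $P$ be a section of infinite order.  For every $b$ outside a meager subset of $\PP^{1}$, the fiber $S_{b}$ is smooth and $P(b)$ generates a dense subgroup of $S_{b}$ in the Euclidean topology.
\end{lem}

\begin{proof}
Over the universal cover of the set of regular values of $f$, we can write the fibers as $\mathbb{C}/(\ZZ\omega_{1} + \ZZ\omega_{2})$ with $\omega_{1}$ and $\omega_{2}$ holomorphic.  We can also lift $P$ to a holomorphic function $z = \xi_{1}\omega_{1} + \xi_{2}\omega_{2}$, where the $\xi_{i}$ are real valued and real analytic.  By Kronecker's theorem, $P(b)$ generates a dense subgroup unless
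\begin{equation*}
k_{1}\xi_{1} + k_{2}\xi_{2} = k_{0}
\end{equation*}
for some integers $k_{i}$ with $(k_{1},k_{2}) \neq (0,0)$.  Each of these countably many equations either defines a closed nowhere dense set or holds identically.  So it suffices to rule out the second possibility.

Suppose that one of the equations holds identically.  After changing the basis $\omega_{1},\omega_{2}$, replacing $P$ by a non-zero multiple, and changing the lift, we may assume that $\xi_{2} = 0$.  Then $\xi_{1} = z/\omega_{1}$ is both holomorphic and real, hence constant.  Thus $P$ is a flat section of the bundle of tori $H_{1}(S_{b},\RR/\ZZ)$, and $P(b)$ is fixed by the monodromy.  By \cite{deligne71} Th\'eor\`eme 4.1.1, the monodromy invariants of $H^{1}(S_{b},\RR) \cong H_{1}(S_{b},\RR)$ are the restrictions of classes in $H^{1}(S,\RR) = 0$.  So the fixed subgroup of the torus is finite.  It follows that $P$ has finite order, a contradiction.
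\end{proof}

\section{Fiber Products} \label{fiberproductsection}

Let $f: S \to \PP^{1}$ and $f': S' \to \PP^{1}$ be fibrations of smooth surfaces with no common critical value.  Set
\begin{equation*}
X = S \times_{\PP^{1}} S'
\end{equation*}
and let $\sigma: X \to S$, $\sigma': X \to S'$, and $\pi: X \to \PP^{1}$ be the natural maps.  At each point of $X$ one of $\sigma$ and $\sigma'$ is smooth, and the fibers of $\pi$ are connected.  Thus $X$ is a smooth irreducible threefold.

The next proposition converts contact between curves on $S$ and on $S'$ into singular curves of degree $1$ on $X$.

\begin{prop} \label{degreeone}
Let $q: S \to \PP^{1}$ and $q': S' \to \PP^{1}$ be fibrations with integral fibers and with sections $R$ and $R'$.  Let $d$ be the intersection number of a fiber of $q$ with a fiber of $f$, and define $d'$ similarly.  Suppose that $d$ and $d'$ are positive and coprime, and set
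\begin{equation*}
\Phi = (q \circ \sigma, q' \circ \sigma'): X \to \PP^{1} \times \PP^{1}.
\end{equation*}
\begin{enumerate}
\item Every fiber of $\Phi$ is an integral curve.
\item There is an ample line bundle $L$ on $X$ with degree $1$ on every fiber of $\Phi$.
\item Let $(x,x') \in X$, let $Q$ and $Q'$ be the fibers of $q$ and $q'$ through $x$ and $x'$, and let $u$ be a local coordinate centered at $f(x) = f'(x')$.  Suppose that $Q$ and $Q'$ are smooth at $x$ and $x'$, and that $(u \circ f)|_{Q}$ and $(u \circ f')|_{Q'}$ vanish there to order at least $m$.  Then the fiber of $\Phi$ through $(x,x')$ has multiplicity at least $m$ at this point.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A fiber of $\Phi$ has the form $C = Q \times_{\PP^{1}} Q'$ for fibers $Q$ of $q$ and $Q'$ of $q'$.  Since $Q$ and $Q'$ are integral and $d,d' > 0$, the maps $f|_{Q}$ and $f'|_{Q'}$ are finite and flat of degrees $d$ and $d'$.  So $\pi|_{C}$ is finite and flat of degree $dd'$.  An irreducible component of $C$, with its reduced structure, dominates both $Q$ and $Q'$.  Its degree over $\PP^{1}$ is therefore divisible by $d$ and by $d'$, hence by $dd'$.  Thus $C$ is irreducible and generically reduced.  By flatness it has no embedded points.

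(2) The curve $C$ has degree $d'$ over $Q$ and degree $d$ over $Q'$.  Since $R \cdot Q = R' \cdot Q' = 1$, the projection formula gives
\begin{equation*}
\sigma^{*}R \cdot C = d' \qquad \textrm{and} \qquad \sigma'^{*}R' \cdot C = d.
\end{equation*}
Choose integers $\beta$ and $\beta'$ with $\beta d' + \beta' d = 1$ and set $B = \beta \sigma^{*}R + \beta' \sigma'^{*}R'$.  Then $B$ has degree $1$ on every fiber of $\Phi$.  By (1) it is ample on every fiber, and so it is $\Phi$-ample by \cite{lazarsfeld04} Theorem 1.7.8.  Hence
\begin{equation*}
L = \OO_{X}(B) \otimes \Phi^{*}\OO(k,k)
\end{equation*}
is ample for $k$ sufficiently large by \cite{lazarsfeld04} Proposition 1.7.10.  It has the same degree as $B$ on the fibers.

(3) The surface $Q \times Q'$ is smooth at $(x,x')$.  Near this point the integral curve $C$ is defined in $Q \times Q'$ by the single equation $u \circ f - u \circ f' = 0$.  By assumption this equation vanishes to order at least $m$.
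\end{proof}

\section{The Threefold} \label{threefoldsection}

We can now assemble the example.

\begin{proof}[Proof of Theorem \ref{maintheorem}:]
Let $(S,f,R)$ be given by Theorem \ref{tangentfibrations} for $p=7$ and let $(S',f',R')$ be given by the same theorem for $p=19$.  After composing $f'$ with an automorphism of $\PP^{1}$, we may assume that $f$ and $f'$ have no common critical value.  This does not affect the conclusions of Theorem \ref{tangentfibrations}.  Let $\pi: X \to \PP^{1}$ be the fiber product.  Its general fiber is a product of two elliptic curves.  Since $X \subset S \times S'$ is the preimage of the diagonal in $\PP^{1} \times \PP^{1}$, adjunction gives $K_{X} = \pi^{*}\OO(2)$.

\bigskip

(1) We may assume that $m \geq 2$.  First consider the section $\Gamma_{0} = R \times_{\PP^{1}} R'$.  Apply Theorem \ref{tangentfibrations} to $S'$ with $M = 7$.  We obtain a fibration $q'$ whose fibers have degree $d' \equiv 19 \pmod{7}$ over the base of $f'$.  In particular $d'$ is positive and prime to $7$.  We may therefore apply Theorem \ref{tangentfibrations} to $S$ with $M = 2d'$.  We obtain a fibration $q$ whose fibers have degree $d \equiv 7 \pmod{2d'}$ over the base of $f$.  Then $d$ is odd, hence positive, and
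\begin{equation*}
\gcd(d,d') = \gcd(7,d') = 1.
\end{equation*}
Let $L$ be the ample line bundle of Proposition \ref{degreeone} (2).  By Theorem \ref{tangentfibrations} (3), every point of $\Gamma_{0}$ satisfies the hypotheses of Proposition \ref{degreeone} (3).  So the fiber of $\Phi$ through such a point is an integral curve of $L$-degree $1$ with multiplicity at least $m$ at the point.

An arbitrary section of $\pi$ has the form $\Gamma = P \times_{\PP^{1}} P'$ for sections $P$ of $f$ and $P'$ of $f'$.  Take $R$ and $R'$ as the zero sections.  The translations by $P$ and $P'$ together induce an automorphism of $X$ that carries $\Gamma_{0}$ to $\Gamma$.  The images of $L$ and of the curves above under this automorphism have the required properties.

\bigskip

(2) Choose sections $P$ of $f$ and $P'$ of $f'$ of infinite order, and consider the sections $kP \times_{\PP^{1}} k'P'$ for all $(k,k') \in \ZZ^{2}$.  By Lemma \ref{density}, for every $b$ outside a meager set these sections meet $\pi^{-1}(b) = S_{b} \times S'_{b}$ in a dense subset.  Such points $b$ are dense in $\PP^{1}$ by Baire's theorem.  Since $\pi$ is an open map, the union of the corresponding fibers is dense in $X$.
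\end{proof}

\begin{cor}
Let $X$ be the threefold of Theorem \ref{maintheorem} and let $U \subset X$ be a non-empty Euclidean open set.
\begin{enumerate}
\item There are points $x,y \in U$ with $\varepsilon(X,x) = 0$ and $\varepsilon(X,y) \geq 1/3$.
\item For every $m$ there is an ample line bundle $L$ such that none of $|L|, |2L|, \ldots, |mL|$ defines a finite-to-one morphism on $U$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose a point $x \in U$ that lies on a section of $\pi$.  Then $\varepsilon(X,x) = 0$.  By \cite{ekl95} we have $\varepsilon(X,y) \geq 1/3$ outside a countable union of proper subvarieties, and such a union does not contain $U$.  This proves (1).  For (2), Theorem \ref{maintheorem} gives $L$ and $C$ with $L \cdot C = 1$ and $\mult_{x}C > m$, and we apply Lemma \ref{linearseries} to the multiples of $L$.
\end{proof}

\subsection{Varieties of General Type}

\begin{proof}[Proof of Theorem \ref{generaltypetheorem}:]
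Let $X$ be the threefold of Theorem \ref{maintheorem} and let $\Sigma \subset X$ be the union of the sections of $\pi$.  Set $Z = X \times \PP^{n-3}$.  Choose a very ample divisor $H$ on $Z$ such that $K_{Z} + H$ is ample, and let $\psi: Y \to Z$ be the double cover branched along a smooth member of $|2H|$.  Then $Y$ is smooth and $K_{Y} = \psi^{*}(K_{Z} + H)$ is ample.

Since $\psi$ is open, the unramified points of $\psi^{-1}(\Sigma \times \PP^{n-3})$ are dense in $Y$.  Let $y$ be such a point and write $\psi(y) = (x,w)$.  Given $m$, choose $L$ and $C$ for the point $x$ as in Theorem \ref{maintheorem}.  The ample line bundle $\psi^{*}(L \boxtimes \OO(1))$ has degree $2$ on the effective cycle $\psi^{*}(C \times \{w\})$.  This cycle has multiplicity at least $m$ at $y$ because $\psi$ is \'etale there.  Thus $\varepsilon(Y,y) \leq 2/m$ for every $m$.
\end{proof}

\subsection{Limits of the Construction}

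The threefold of Theorem \ref{maintheorem} is minimal of Kodaira dimension $1$.  The following known facts show that one cannot take the canonical class to be numerically trivial, and that a surface example would have curves of unbounded negative self-intersection on a one-point blow-up.  The second statement is taken from \cite{bauer12}.

\begin{prop} \label{obstructions}
Let $X$ be a smooth variety of dimension $n$ and let $x \in X$.
\begin{enumerate}
\item If $-K_{X}$ is nef, then $\varepsilon(X,x)$ has a positive lower bound depending only on $n$.
\item Suppose that $n = 2$ and that every irreducible curve on the blow-up of $X$ at $x$ has self-intersection at least $-c$.  Then $\varepsilon(X,x) \geq 1/\sqrt{c+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be ample and let $C$ be an irreducible curve of multiplicity $m$ at $x$.

(1) Since $L - K_{X}$ is ample, \cite{kollar93} Theorem 1.1 shows that $|kL|$ is basepoint free for some $k$ depending only on $n$.  The corresponding morphism is finite, so $L \cdot C \geq m/k$ by Lemma \ref{linearseries}.

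(2) We have $C^{2} \geq m^{2} - c$.  By the Hodge index theorem
\begin{equation*}
(L \cdot C)^{2} \geq \max \{ 1, m^{2} - c \} \geq \frac{m^{2}}{c+1}. \qedhere
\end{equation*}
\end{proof}

\begin{ques}
Is there a smooth rationally connected variety $X$ such that $\varepsilon(X,x) = 0$ for a Zariski dense set of points $x$?
\end{ques}

The exceptional set in the theorem of \cite{ekl95} is a countable union of subvarieties, and we have seen that it can be dense.  So it is no longer clear that it misses any algebraic point.

\begin{ques}
Let $X$ be a smooth variety defined over $\overline{\mathbb{Q}}$.  Is there always a point $x \in X(\overline{\mathbb{Q}})$ with $\varepsilon(X,x) > 0$?
\end{ques}

\end{document}
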